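\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theor]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CDD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\title{On the Beauville--Catanese conjecture for liftable varieties in positive characteristic}
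\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the theorem of Green, Lazarsfeld and Simpson on the linearity of cohomology jump loci fails, in every characteristic $p>0$, for smooth projective varieties that lift to the ring of Witt vectors. In fact, every closed subset of every abelian variety is cut out on a torsion coset of order prime to $p$ by a jump locus of such a variety of dimension $p+1$. No smaller dimension has this property.
\end{abstract}

\parskip=3pt
\parindent=0pt

\section{Introduction}

Let $k$ be an algebraically closed field. Let $X$ be a \emph{variety} over $k$, by which we always mean a connected smooth projective $k$-scheme. Let $\Pic^0(X)$ be its Picard variety, with the reduced structure. For $L\in\Pic^0(X)$ we put
$$
h^{i,j}(X,L):=\dim_k H^j(X,\Omega^i_X\otimes L),\qquad h^r(X,L):=\sum_{i+j=r}h^{i,j}(X,L).
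$$
The \emph{jump loci} of $X$ are the closed subsets
$$
S^{i,j}_m(X):=\{L\in\Pic^0(X)\ |\ h^{i,j}(X,L)\geqslant m\}.
$$
In characteristic $0$ they have the following structure, which was conjectured by Beauville and Catanese.

\begin{theor}[Beauville--Catanese conjecture; Green--Lazarsfeld \cite{GL}, Simpson \cite{Sim}]
If $k$ has characteristic $0$, then each $S^{i,j}_m(X)$ is a finite union of translates of abelian subvarieties by torsion points.
\label{GLS}
\end{theor}

From now on $k$ has characteristic $p>0$, and $W=W(k)$ is its ring of Witt vectors. We call a variety \emph{liftable} if it is the special fibre of a smooth projective $W$-scheme.

The theory of Green and Lazarsfeld does not carry over to arbitrary varieties in characteristic $p$: Hacon and Kov\'acs \cite{HK} showed that generic vanishing fails, and Hacon and Patakfalvi \cite{HP} developed a substitute based on the Frobenius morphism. Under a lifting hypothesis there are positive results. Pink and Roessler \cite{PR} gave a new proof of Theorem \ref{GLS} by reduction modulo $p$, based on the inequality
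\begin{equation}
h^r(X,L)\leqslant h^r(X,L^{\otimes p}).
\label{ineq}
\end{equation}
This inequality follows from the decomposition theorem of Deligne and Illusie \cite{DI} if $X$ lifts to $W/p^2$ and either $\dim X\leqslant p$ or $r<p$. Pink and Roessler also deduced from it partial analogues of Theorem \ref{GLS} in characteristic $p$; see \cite{EO} for related work.

The question that remains is whether a lifting is enough to make Theorem \ref{GLS} true. Petrov \cite{Pet} showed that the de Rham complex of a liftable variety of dimension $p+1$ need not decompose. His example approximates the classifying stack of a finite group scheme, so its Picard variety is a point and it does not bear on jump loci.

We answer the question in the negative. The jump loci of liftable varieties turn out to be as complicated as arbitrary closed subsets of abelian varieties.

\begin{theor}
Let $Q$ be an abelian variety over $k$ and let $Z\subseteq Q$ be a closed subset. Suppose that
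\begin{itemize}
\item[\rm (a)] $(i,j)=(p,0)$ and $n\geqslant p+1$, or
\item[\rm (b)] $(i,j)=(0,p+1)$ and $n\geqslant p+2$.
\end{itemize}
Then there exist
\begin{itemize}
\item a liftable variety $X$ of dimension $n$;
\item a homomorphism $\alpha:Q\to\Pic^0(X)$, injective on $k$-points;
\item a line bundle $M\in\Pic^0(X)$ of finite order prime to $p$;
\item an integer $m$,
\end{itemize}
such that
\begin{equation}
Z(k)=\{y\in Q(k)\ |\ M\otimes\alpha(y)\in S^{i,j}_m(X)\}.
\label{cut}
\end{equation}
\label{main}
\end{theor}

Nothing is assumed about liftings of the pair $(Q,Z)$. Case (b) concerns the groups $H^j(X,L)$, which are the ones most used in birational geometry.

\begin{cor}
For every $n\geqslant p+1$ there are a liftable variety $X$ of dimension $n$ and an integer $m$ such that $S^{p,0}_m(X)$ is not a finite union of translates of abelian subvarieties, and such that \eqref{ineq} fails for $r=p$ and some $L\in\Pic^0(X)$. For $n\geqslant p+2$, the same holds with $S^{0,p+1}_m(X)$ and $r=p+1$.
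\label{maincor}
\end{cor}

By the next proposition, neither the dimension $p+1$ nor the degree $i+j=p$ in Theorem \ref{main}(a) can be lowered. Its proof is an instance of the argument of \cite{PR}.

\begin{prop}
Let $Q$ be an ordinary abelian surface and let $Z\subset Q$ be an irreducible curve that is not a translate of an elliptic curve. Let $X$ be a variety satisfying \eqref{ineq} for $r=i+j$ and all $L\in\Pic^0(X)$. Then \eqref{cut} holds for no choice of $\alpha$, $M$ and $m$ as in Theorem \ref{main}.
\label{sharp}
\end{prop}

{\bf Remark.} We do not decide whether Theorem \ref{GLS} holds in full for liftable varieties of dimension at most $p$, which is the range studied in \cite{PR}. Nor do we know whether case (b) has an analogue for $(i,j)=(0,p)$ and $n=p+1$.

The proof has two independent halves. The first starts from a fibration over a curve whose cohomology contains a line bundle of positive degree, in a place where this is impossible in characteristic $0$. We show that base changes of such a fibration realize every closed subset. The second half constructs liftable fibrations of this kind over a unitary Shimura curve.

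Section 2 collects lemmas on complete intersections and on curves. Section 3 contains the first half of the proof, and deduces the results stated above from Theorem \ref{key}. Section 4 proves that theorem. The relation with Petrov's work is discussed further in Remark \ref{rempet}.

\section{Preliminaries}

A \emph{curve} is a variety of dimension $1$, unless it is given as a closed subset of an abelian surface. For a coherent sheaf $E$ on a curve we write $h^0(E)$ and $h^1(E)$ for the dimensions of its cohomology groups. The characteristic function of a set $Z$ is denoted by $\one_Z$.

\subsection{Complete intersections and liftings}

The two lemmas of this subsection are standard.

\begin{lemma}
Let $Y$ be a variety, let $T$ be a $k$-scheme of finite type and let $E$ be a vector bundle on $Y\times T$. Let $1\leqslant d\leqslant\dim Y$. There is a variety $Y'\subseteq Y$ of dimension $d$ such that
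$$
H^j(Y,E_t)\to H^j(Y',E_t|_{Y'})
$$
is bijective for all $j<d$ and all $t\in T(k)$. If $Y$ is liftable, then $Y'$ can be chosen liftable.
\label{lef}
\end{lemma}

\begin{proof}
By induction we may assume that $d=\dim Y-1$. Embed $Y$ in a projective space. Relative Serre vanishing and Serre duality give $H^j(Y,E_t(-s))=0$ for all $j\leqslant d$ and all $t$, once $s$ is large. Let $Y'$ be the intersection of $Y$ with a general hypersurface of such a degree $s$. It is smooth and connected, and the restriction sequence gives the first assertion. If $Y$ is liftable, take the embedding to be defined over $W$ and lift the equation of the hypersurface.
\end{proof}

\begin{lemma}
Let $\CC$ be a smooth projective $W$-scheme whose special fibre is a curve $C$. Every finite separable morphism of curves $g:D\to C$ is the special fibre of a finite flat morphism $\CDD\to\CC$, with $\CDD$ smooth and projective over $W$.
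\label{liftcover}
\end{lemma}

\begin{proof}
Suppose that $(D,g)$ has been lifted to $W/p^s$, and choose a further lifting of the curve to $W/p^{s+1}$. The obstruction to extending the morphism lies in $H^1(D,g^*T_C)$. Changing the lifting of the curve by a class in $H^1(D,T_D)$ changes the obstruction, up to sign, by the image of this class. The map $H^1(D,T_D)\to H^1(D,g^*T_C)$ is surjective, because $T_D\to g^*T_C$ is injective with torsion cokernel. So the obstruction can be made zero.

We obtain a formal lifting of $(D,g)$, which is algebraic by Grothendieck's existence theorem. Finiteness and flatness can be checked on the special fibre.
\end{proof}

\subsection{Effective line bundles on curves}

We now show that every closed subset of an abelian variety is cut out by a Brill--Noether locus.

\begin{lemma}
Let $Q'$ be a non-zero abelian variety and let $Z'\subseteq Q'$ be closed. There are a curve $B$, a homomorphism $Q'\to\Pic^0(B)$, $y\mapsto L_y$, and a line bundle $G$ on $B$, such that $L_y$ is non-trivial for $y\neq0$ and
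$$
h^0(G\otimes L_y)=\one_{Z'}(y)\qquad\text{for all }y\in Q'(k).
$$
\label{BN}
\end{lemma}

\begin{proof}
Let $A$ be the dual of $Q'$ and let $P_y\in\Pic^0(A)$ correspond to $y$. The Fourier--Mukai transform $\Phi:D^b(Q')\to D^b(A)$ is an equivalence. It sends $k(y)$ to $P_y$ and ample line bundles to vector bundles (see \cite{Muk}).

Choose an ample line bundle $H$ on $Q'$ and sections $s_1,\dots,s_r$ of $H$ with common zero set $Z'$. They define a map $s:H^{\oplus r}\to H^{\otimes2}$. Put $E_0:=\Phi(H^{\otimes 2})^\vee$ and $E_1:=\Phi(H^{\oplus r})^\vee$, so that $s$ induces a map $E_0\to E_1$. Since $\Phi$ is fully faithful, the map
$$
H^0(A,E_0\otimes P_y)\to H^0(A,E_1\otimes P_y)
$$
is identified with $\Hom(H^{\otimes2},k(y))\to\Hom(H^{\oplus r},k(y))$. Its kernel therefore has dimension $\one_{Z'}(y)$.

Let $B_0\subseteq A$ be a curve given by Lemma \ref{lef} for the family $(\CO\oplus E_0\oplus E_1)\otimes P_y$. Let $\CG$ be the direct sum of $\ker(E_0|_{B_0}\to E_1|_{B_0})$ and a line bundle of negative degree. This is a non-zero vector bundle on $B_0$, and
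$$
h^0(\CG\otimes P_y|_{B_0})=\one_{Z'}(y),\qquad h^0(P_y|_{B_0})=0\ \text{ for }y\neq0.
$$
Let $\mP(\CG)$ be the bundle of one-dimensional quotients of $\CG$. Let $B\subseteq\mP(\CG)$ be a curve given by Lemma \ref{lef} for the family $(\CO\oplus\CO(1))\otimes P_y$. We take $G:=\CO(1)|_B$, and we let $L_y$ be the pull-back of $P_y$ to $B$.
\end{proof}

\section{Proof of Theorem \ref{main} \& Corollary \ref{maincor}}

By a \emph{fibration} we mean a morphism $f:Y\to C$ from a variety onto a curve whose generic fibre $Y_\eta$ is smooth and geometrically connected. It is \emph{liftable} if it is the special fibre of a morphism of smooth projective $W$-schemes. We attach to $f$ the sheaf
$$
\CK(f):=\text{image of }f_*\Omega^p_{Y/k}\text{ in the constant sheaf }H^0(Y_\eta,\Omega^p_{Y_\eta/\eta}).
$$
It consists of the relative $p$-forms that come, locally on $C$, from absolute $p$-forms. We define $\CF(f)$ by the exact sequence
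\begin{equation}
0\to\Omega^1_C\otimes\CF(f)\to f_*\Omega^p_{Y/k}\to\CK(f)\to0.
\label{seq}
\end{equation}
All three terms are coherent and torsion-free, and so they are vector bundles.

The geometric input is the following result, whose proof occupies section \ref{sec4}.

\begin{theor}
\begin{itemize}
\item[\rm (a)] There is a liftable fibration $f:Y\to C$ with $\dim Y=p+1$ such that $\CK(f)$ has an invertible subsheaf of positive degree.
\item[\rm (b)] There is a liftable fibration $f:Y\to C$ with $\dim Y\geqslant p+2$ such that $R^{p+1}f_*\CO_Y$ has an invertible subsheaf of positive degree.
\end{itemize}
\label{key}
\end{theor}

\subsection{The base change}

The next proposition turns an invertible subsheaf of positive degree into a prescribed jump locus.

\begin{prop}
Let $B$ and $C$ be curves, let $G$ be a line bundle on $B$ and let $\Sigma\subset C$ be a non-empty finite set. Let $E_1,\dots,E_r$ be vector bundles on $C$. Let $N$ be of maximal degree among the invertible subsheaves of $E_1,\dots,E_r$, and suppose that $\deg N>0$.

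Then there are a curve $D$ and finite morphisms $g:D\to C$ and $h:D\to B$, with $g$ \'etale above $\Sigma$, such that
$$
h^0(g^*E\otimes h^*L)=h^0(E\otimes N^{-1})\cdot h^0(G\otimes L)
$$
for all $E\in\{\CO_C,E_1,\dots,E_r\}$ and all non-trivial $L\in\Pic^0(B)$.
\label{bc}
\end{prop}

\begin{proof}
Let $d:=\deg N$ and $\gamma:=\max(1,\deg G)$. Choose $e\geqslant d$ such that each bundle $E$ in the statement is a successive extension of line bundles of degree at most $e$. Choose a very ample line bundle $H_C$ on $C$ of degree $a>d$. Then choose a very ample line bundle $H_B$ on $B$ whose degree $b$ satisfies
$$
db\geqslant2\gamma a,\qquad db>2\gamma e.
$$
Let $D_0\subset C\times B$ be a general member of $|H_C\boxtimes H_B|$. By Bertini's theorem it is a smooth connected curve, transversal to $\{c\}\times B$ for all $c\in\Sigma$. The projection $D_0\to C$ has degree $b$ and is \'etale above $\Sigma$. The projection $D_0\to B$ has degree $a$. The line bundle $J:=(N\boxtimes G^{-1})|_{D_0}$ satisfies
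$$
\deg J\geqslant db-\gamma a\geqslant db/2>0.
$$

Let $s\geqslant2$ be an integer prime to $p$ such that $J^{\otimes s}$ is very ample. Choose a section of $J^{\otimes s}$ with simple zeros, none of them above $\Sigma$. Let $D\to D_0$ be the cyclic cover obtained by extracting an $s$-th root of this section. It is smooth, it is connected because it has totally ramified points, and it is \'etale above $\Sigma$. Let $g$ and $h$ be the induced maps to $C$ and $B$.

The direct image of $\CO_D$ on $D_0$ is $\bigoplus_{l=0}^{s-1}J^{-l}$. Hence
\begin{equation}
H^0(D,g^*E\otimes h^*L)=\bigoplus_{l=0}^{s-1}H^0(D_0,V_l|_{D_0}),\qquad V_l:=(E\otimes N^{-l})\boxtimes(G^{l}\otimes L).
\label{sum}
\end{equation}

Suppose first that $l\gamma\geqslant b$. Then $ld>2e$. The bundle $V_l|_{D_0}$ is a successive extension of line bundles of degree at most $eb-ldb/2<0$, so it has no sections.

Suppose next that $l\gamma<b$. This range contains $l=0$ and $l=1$, since $b>2\gamma$. The bundle $E\otimes N^{-l}\otimes H_C^{-1}$ has no sections, because $\deg(N^l\otimes H_C)>d$. The bundle $G^l\otimes L\otimes H_B^{-1}$ has none either, because its degree is negative. By the K\"unneth formula, $H^0$ and $H^1$ of $V_l(-D_0)$ vanish. Therefore
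$$
H^0(D_0,V_l|_{D_0})=H^0(C,E\otimes N^{-l})\otimes H^0(B,G^l\otimes L).
$$
For $l=0$ the second factor vanishes, since $L$ is non-trivial. For $l\geqslant2$ the first factor vanishes, since $ld>d$. Only the term $l=1$ of \eqref{sum} remains.
\end{proof}

\begin{lemma}
Let $f:Y\to C$ be a liftable fibration. There is a non-empty finite set $\Sigma\subset C$ with the following property. If $g:D\to C$ is a finite morphism of curves, \'etale above $\Sigma$, then $f_D:Y_D:=Y\times_CD\to D$ is a liftable fibration, and
$$
\CK(f_D)\simeq g^*\CK(f),\qquad\CF(f_D)\simeq g^*\CF(f).
$$
\label{pull}
\end{lemma}

\begin{proof}
Choose $\Sigma$ such that, over $C\setminus\Sigma$, the morphism $f$ is smooth and $R^1f_*\Omega^{p-1}_{Y/C}$ is locally free. The curve $D$ is covered by the \'etale locus $D_1$ of $g$ and by $D_2:=g^{-1}(C\setminus\Sigma)$. The scheme $Y_D$ is \'etale over $Y$ above $D_1$, and smooth over $D$ above $D_2$. So it is smooth over $k$. It is connected, being flat over $D$ with connected generic fibre.

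Let $\CY\to\CC$ be a lifting of $f$. The morphism $g$ is separable, so it has a lifting $\CDD\to\CC$ by Lemma \ref{liftcover}. The scheme $\CY\times_\CC\CDD$ is projective and flat over $W$ with smooth special fibre. It is therefore smooth, and $f_D$ is liftable.

Over $D_1$, the two isomorphisms follow from flat base change. Over $C\setminus\Sigma$, the sequence
$$
0\to f^*\Omega^1_C\otimes\Omega^{p-1}_{Y/C}\to\Omega^p_{Y/k}\to\Omega^p_{Y/C}\to0
$$
shows that $\CF(f)=f_*\Omega^{p-1}_{Y/C}$ and that $\CK(f)$ is the kernel of the connecting map
$$
\delta:f_*\Omega^p_{Y/C}\to\Omega^1_C\otimes R^1f_*\Omega^{p-1}_{Y/C}.
$$
The same description applies to $f_D$ over $D_2$, with connecting map $(dg\otimes1)\circ g^*\delta$. The map $dg\otimes1$ is injective, because $dg\neq0$ and $R^1f_*\Omega^{p-1}_{Y/C}$ is locally free. This gives the two isomorphisms over $D_2$. They agree with the previous ones at the generic point, so they glue.
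\end{proof}

\subsection{End of proof}

\begin{proof}[Proof of Theorem \ref{main}]
Multiplying $X$ by a projective space changes neither $h^{p,0}$ nor $h^{0,p+1}$. So we may assume that $n=p+1$ in case (a) and that $n=p+2$ in case (b).

Let $Q_0$ be an elliptic curve and let $x\in Q_0(k)$ be a point of odd prime order different from $p$. Put $Q':=Q\times Q_0$ and $T:=Q\times\{x\}$. Then $0\notin T$ and $T\cap(-T)=\emptyset$. Let $f:Y\to C$ be the fibration given by the corresponding case of Theorem \ref{key}, and let $\Sigma$ be as in Lemma \ref{pull}.

{\it Case} (a). Let $E_1:=\CK(f)$ and $E_2:=\CF(f)^\vee$. Let $N$ be of maximal degree among their invertible subsheaves. By Theorem \ref{key}(a), $\deg N>0$. Put
$$
u:=h^0(E_1\otimes N^{-1}),\qquad v:=h^0(E_2\otimes N^{-1}),
$$
so that $u+v>0$. Let $Z':=Z\times\{x\}$ if $u>0$, and let $Z':=-(Z\times\{x\})$ if $u=0$. Take $B$, $G$ and $L_y$ from Lemma \ref{BN}, and then $D$, $g$ and $h$ from Proposition \ref{bc}. By Lemma \ref{pull}, $X:=Y_D$ is a liftable variety of dimension $p+1$.

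Let $y\in T(k)$. Proposition \ref{bc}, Lemma \ref{pull} and Serre duality give
$$
h^0(\CK(f_D)\otimes h^*L_y)=u\cdot\one_{Z'}(y),\qquad
h^1(\Omega^1_D\otimes\CF(f_D)\otimes h^*L_y)=v\cdot\one_{Z'}(-y).
$$
Since $T\cap(-T)=\emptyset$, one of these two numbers is zero. The cohomology sequence of \eqref{seq} for $f_D$, twisted by $h^*L_y$, therefore yields
$$
h^{p,0}(X,f_D^*h^*L_y)=\chi+u\cdot\one_{Z'}(y)+v\cdot\one_{Z'}(-y),
$$
where $\chi$ is the Euler characteristic of $\Omega^1_D\otimes\CF(f_D)$. By the choice of $Z'$, the right-hand side exceeds $\chi$ exactly when $y\in Z\times\{x\}$. So \eqref{cut} holds with
$$
\alpha(z):=f_D^*h^*L_{(z,0)},\qquad M:=f_D^*h^*L_{(0,x)},\qquad m:=\chi+1.
$$
If $z\neq0$, then $\alpha(z)$ has no non-zero section. This follows from $f_{D*}\CO_X=\CO_D$ and from Proposition \ref{bc} with $E=\CO_C$. Hence $\alpha$ is injective on $k$-points.

{\it Case} (b). Let $E_1$ be the quotient of $R^{p+1}f_*\CO_Y\oplus R^pf_*\CO_Y$ by its torsion. Let $N\subseteq E_1$ be invertible of maximal degree. By Theorem \ref{key}(b), $\deg N>0$. Put $u:=h^0(E_1\otimes N^{-1})>0$ and $Z':=Z\times\{x\}$. Construct $B$, $G$, $L_y$, $D$, $g$ and $h$ as before.

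For $y\in T(k)$, flat base change and the Leray spectral sequence give
$$
h^{0,p+1}(Y_D,f_D^*h^*L_y)=h^0(g^*R^{p+1}f_*\CO_Y\otimes h^*L_y)+h^1(g^*R^{p}f_*\CO_Y\otimes h^*L_y).
$$
Euler characteristics do not depend on $y$, and neither do the contributions of the torsion subsheaves. So there is a constant $\chi$ such that the right-hand side equals
$$
\chi+h^0(g^*E_1\otimes h^*L_y)=\chi+u\cdot\one_{Z'}(y).
$$
Lemma \ref{lef} provides a liftable variety $X\subseteq Y_D$ of dimension $p+2$ such that restriction to $X$ preserves the cohomology of every $f_D^*h^*L_y$, $y\in Q'(k)$, in degrees at most $p+1$. We define $\alpha$, $M$ and $m$ as in case (a) and restrict the line bundles to $X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Suppose that \eqref{cut} holds, and put $\varphi(y):=h^{i+j}(X,M\otimes\alpha(y))$. This is a sum of upper semicontinuous functions on $Q$, one of which exceeds its generic value on $Z$. Hence $Z$ lies in the proper closed subset $Z_1:=\{\varphi>\min\varphi\}$.

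Choose $s\geqslant1$ with $M^{\otimes p^s}\simeq M$. By \eqref{ineq}, we have $p^sZ_1\subseteq Z_1$. The curves $p^{ls}Z$, $l\geqslant0$, are thus finite in number, and one of them, say $Z_2$, satisfies $p^tZ_2=Z_2$ for some $t\geqslant1$. Intersecting with an ample class shows that $[p^t]:Z_2\to Z_2$ has degree $p^{2t}$.

Like $Z$, the curve $Z_2$ is not a translate of an elliptic curve, so its geometric genus is at least $2$. By the Riemann--Hurwitz formula, $[p^t]:Z_2\to Z_2$ is purely inseparable. But $Q$ is ordinary, so $[p^t]$ is the $t$-fold relative Frobenius followed by an \'etale isogeny. Its inseparable degree on $Z_2$ is therefore $p^t$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Apply Theorem \ref{main} to a pair $(Q,Z)$ as in Proposition \ref{sharp}. The inverse image of a translate of an abelian subvariety under $y\mapsto M\otimes\alpha(y)$ is either empty or a translate of a closed subgroup. The curve $Z$ is not a finite union of such sets, which proves the assertion about $S^{i,j}_m(X)$. The failure of \eqref{ineq} follows from Proposition \ref{sharp}.
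\end{proof}

\section{Positive line bundles in the cohomology of liftable fibrations}
\label{sec4}

We now prove Theorem \ref{key}. From the earlier sections we use only the definitions of a fibration and of $\CK(f)$.

Let $F^+$ be a real quadratic field in which $p$ is inert. Let $F$ be its compositum with an imaginary quadratic field in which $p$ splits. Then $F$ is a quartic CM field, unramified at $p$. There are four embeddings $\tau:\CO_F\to W$, and they are distinct modulo $p$. We write $\bar\tau$ for the composition of $\tau$ with complex conjugation.

Endow $F^2$ with the diagonal hermitian form $\langle1,\epsilon\rangle$, where $\epsilon\in\CO_{F^+}$ is prime to $p$ and has negative norm. This form is unimodular at $p$. It has signature $(1,1)$ at one real place of $F^+$ and is definite at the other.

Consider the associated moduli problem of PEL type, with a sufficiently fine level structure prime to $p$. By \cite[\S5]{Kot} and \cite[Th.~1.4.1.11, Cor.~7.2.3.10]{Lan}, it is represented over $W$ by a non-empty smooth quasi-projective scheme of relative dimension $1$. Let $\CC$ be a connected component and let $\pi:\CA\to\CC$ be the universal abelian fourfold. It carries an action of $\CO_F$, and a polarization $\lambda$ of degree prime to $p$ whose Rosati involution induces complex conjugation.

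The ring $\CO_F$ acts by pull-back on the Hodge sequence
$$
0\to\omega\to\CH\to U\to0,\qquad\omega:=\pi_*\Omega^1_{\CA/\CC},\quad\CH:=H^1_{\rm dR}(\CA/\CC),\quad U:=R^1\pi_*\CO_\CA.
$$
The sequence splits into eigenspaces indexed by the embeddings $\tau$. Each $\CH_\tau$ has rank $2$. The bundles $\omega_\tau$ have ranks $1,1$ for one conjugate pair of embeddings and ranks $0,2$ for the other.

The scheme $\CC$ is projective over $W$. Indeed, the character group of the toric part of a semistable degeneration is a projective $\CO_F$-module. If it were non-zero, then all the $\omega_\tau$ would be non-zero. So the valuative criterion of properness is satisfied.

Let $\tau_1$ be the embedding with $\omega_{\tau_1}=0$, and let $\tau_0$ be its composition with the Frobenius automorphism of $W$. Since $p$ is inert in $F^+$, these two embeddings differ on $F^+$. Thus $\omega_{\tau_0}$ and $\omega_{\bar\tau_0}$ are line bundles. We write $A\to C$ for the special fibre of $\CA\to\CC$, and we keep the notation $\omega$, $\CH$, $U$ for the restrictions to $C$. Let $\Fr$ be the absolute Frobenius of $C$.

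The following facts are well known; see \cite{SZZ} for a study of such bundles on Shimura curves.

\begin{lemma}
The line bundles $\omega_{\tau_0}$ and $\omega_{\bar\tau_0}$ have positive degree. On $C$, there is an injection $\omega_{\tau_0}\hookrightarrow\Fr^*U$.
\label{shim}
\end{lemma}

\begin{proof}
Degrees may be computed on the generic fibre of $\CC$. There each $\CH_\tau$ has a connection, and so has degree $0$. The polarization identifies $\omega_{\bar\tau_0}$ with $(\CH_{\tau_0}/\omega_{\tau_0})^\vee$, so $\deg\omega_{\bar\tau_0}=\deg\omega_{\tau_0}$. Since $\omega_{\bar\tau_1}=\CH_{\bar\tau_1}$, we get $\deg\omega=2\deg\omega_{\tau_0}$. This is positive, because the determinant of the Hodge bundle is ample on the moduli space of polarized abelian varieties and our family is not isotrivial.

The conjugate filtration exhibits $\Fr^*U$ as an $\CO_F$-stable subbundle of $\CH$ on $C$. The ring $\CO_F$ acts on $\Fr^*(U_{\tau_1})$ through $\tau_0$, so $\Fr^*(U_{\tau_1})$ is a subbundle of $\CH_{\tau_0}$. Both have rank $2$. Hence $\Fr^*(U_{\tau_1})\simeq\CH_{\tau_0}\supseteq\omega_{\tau_0}$.
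\end{proof}

For part (a) we need a relation in relative Hodge cohomology. Let $C'\subseteq C$ be an affine open subset with an \'etale coordinate $t$. For a smooth $C'$-scheme $V$, put
$$
\mathrm{H}(V):=\bigoplus_{a,b}H^b(V,\Omega^a_{V/C'}).
$$
This algebra is graded-commutative for the total degree. The algebra $\Omega^\bullet_{V/C'}$ is the quotient of $\Omega^\bullet_{V/k}$ by the square-zero ideal $dt\wedge\Omega^{\bullet-1}_{V/C'}$. Write the resulting connecting map as $dt\cdot\theta$, where
$$
\theta:H^b(V,\Omega^a_{V/C'})\to H^{b+1}(V,\Omega^{a-1}_{V/C'}).
$$
The connecting map is an odd derivation and $dt$ is odd, so
$$
\theta(xy)=\theta(x)\,y+x\,\theta(y).
$$
The map $\theta$ is $\CO(C')$-linear and commutes with pull-back by $C'$-morphisms. Its kernel consists of the classes that come from $H^b(V,\Omega^a_{V/k})$. In particular, it kills the first Chern class of every line bundle.

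Let $P$ be the pull-back of the Poincar\'e bundle to $\CA\times_\CC\CA$ by $1\times\lambda$. Fix a $\mZ$-basis $\beta_1,\dots,\beta_4$ of $\CO_F$ and put $P_l:=(\beta_l\times1)^*P$. We take $C'$ so small that, for $\tau\in\{\tau_0,\bar\tau_0\}$, the line bundles $\omega_\tau$ and $U_\tau$ have generators $e_\tau$ and $u_\tau$ over $C'$.

\begin{lemma}
For $\tau\in\{\tau_0,\bar\tau_0\}$, the class
$$
e_\tau\otimes\theta(e_{\bar\tau})-\theta(e_\tau)\otimes e_{\bar\tau}\ \in\ \mathrm{H}\bigl((A\times_CA)|_{C'}\bigr)
$$
is an $\CO(C')$-linear combination of $c_1(P_1),\dots,c_1(P_4)$.
\label{rel}
\end{lemma}

\begin{proof}
The bundle $P$ is trivial on both axes, so $c:=c_1(P)$ lies in the sum of the K\"unneth components $\omega\otimes U$ and $U\otimes\omega$. Its component in $\omega\otimes U$ is a perfect tensor: up to sign, it is the isomorphism $d\lambda:{\rm Lie}(A)\to{\rm Lie}(A^\vee)=U$.

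For $\beta\in\CO_F$ we have $(\beta\times1)^*P\simeq(1\times\bar\beta)^*P$. It follows that $c=\sum_\sigma c_\sigma$, where $\sigma$ runs through the four embeddings and
$$
c_\sigma\in(\omega_\sigma\otimes U_{\bar\sigma})\oplus(U_\sigma\otimes\omega_{\bar\sigma}).
$$
Moreover $c_1(P_l)=\sum_\sigma\sigma(\beta_l)\,c_\sigma$. The matrix $(\sigma(\beta_l))$ is invertible modulo $p$, because $p$ is unramified in $F$. So each $c_\sigma$ is a $k$-linear combination of the $c_1(P_l)$. In particular, $\theta(c_\sigma)=0$.

Now write
$$
c_\tau=\mu\,e_\tau\otimes u_{\bar\tau}+\nu\,u_\tau\otimes e_{\bar\tau}.
$$
The function $\mu$ is a unit, by perfectness. Since $\theta$ commutes with $\CO_F$, there are functions $\kappa,\bar\kappa$ with $\theta(e_\tau)=\kappa\,u_\tau$ and $\theta(e_{\bar\tau})=\bar\kappa\,u_{\bar\tau}$. Also $\theta$ vanishes on $U$. The equation $\theta(c_\tau)=0$ thus reads $\mu\kappa+\nu\bar\kappa=0$. Consequently
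$$
\mu^{-1}\bar\kappa\,c_\tau=e_\tau\otimes\theta(e_{\bar\tau})-\theta(e_\tau)\otimes e_{\bar\tau}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}(a)]
Let $\CA^p$ be the $p$-th fibre power of $\CA$ over $\CC$. We shall use the $4(p-1)$ line bundles
\begin{equation}
{\rm pr}_{s,s+1}^*P_l\qquad(1\leqslant s<p,\ 1\leqslant l\leqslant4)
\label{list}
\end{equation}
on $\CA^p$.

{\it Step 1: making the bundles \eqref{list} into $p$-th powers.} This is a variant of the covering trick of Bloch and Gieseker \cite{BG}, arranged in the manner of the Godeaux--Serre construction \cite{Ser}.

Let $\mP^{p+1}\hookrightarrow\mP^{q-1}$ be the $p$-th Veronese embedding over $W$, and let $\Lambda$ be a line bundle on $\CA^p$. In the projective bundle of lines in $\CO^{\oplus q}\oplus\Lambda^{\oplus q}$, let $\overline\CV_\Lambda$ be the closed subscheme of points $[v:v']$ such that $v$ and $v'$ both satisfy the homogeneous equations of the Veronese variety. Let $\CV_\Lambda$ be the open subscheme where $v\neq0$ and $v'\neq0$.

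The scheme $\CV_\Lambda$ is the $\mathbb{G}_m$-torsor over $\CA^p\times\mP^{p+1}\times\mP^{p+1}$ of isomorphisms
$$
\CO(-p,0)\xrightarrow{\ \sim\ }\Lambda\otimes\CO(0,-p).
$$
So the pull-back of $\Lambda$ to $\CV_\Lambda$ is a $p$-th power. The morphism $\CV_\Lambda\to\CA^p$ is smooth, with geometrically irreducible fibres of dimension $2p+3$. The fibres of $\overline\CV_\Lambda\setminus\CV_\Lambda$ have dimension $p+1$.

Let $\CV\subseteq\overline\CV$ be the fibre products over $\CA^p$ of these schemes, for $\Lambda$ in the list \eqref{list}. Let $V\subseteq\overline V$ be their special fibres. Then $\overline\CV$ is projective over $W$, the morphism $\CV\to\CA^p$ is smooth, $V$ is irreducible, and
\begin{equation}
\dim(\overline V\setminus V)\leqslant\dim V-(p+2).
\label{codim}
\end{equation}
The bundles \eqref{list} are $p$-th powers on $V$, so their first Chern classes in Hodge cohomology vanish there.

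{\it Step 2: a relative $p$-form that extends.} For $1\leqslant s\leqslant p$, put $\tau(s):=\tau_0$ if $s$ is odd and $\tau(s):=\bar\tau_0$ if $s$ is even. Over an open set $C'$ as above, let $e_s\in\mathrm{H}(V|_{C'})$ be the pull-back of $e_{\tau(s)}$ from the $s$-th factor of $A^p$. By Lemma \ref{rel} and Step 1,
$$
e_s\,\theta(e_{s+1})=\theta(e_s)\,e_{s+1}\qquad(1\leqslant s<p).
$$
So the $p$ terms in the Leibniz expansion of $\theta(e_1\cdots e_p)$ are all equal, and
\begin{equation}
\theta(e_1\cdots e_p)=\sum_{s=1}^pe_1\cdots\theta(e_s)\cdots e_p=p\cdot\theta(e_1)\,e_2\cdots e_p=0.
\label{leibniz}
\end{equation}
Hence the relative form $e_1\wedge\dots\wedge e_p$ is the image of a section of $\Omega^p_{V/k}$ over $V|_{C'}$. It vanishes nowhere, because $V\to A^p$ is smooth.

{\it Step 3: cutting down.} Embed $\overline\CV$ in a projective space over $W$ and fix $c\in C(k)$. Let $Y$ be the intersection of $\overline V$ with a general linear subspace $\Pi$ of codimension $\dim V-(p+1)$. By \eqref{codim}, $Y$ is contained in $V$. By Bertini's theorems \cite[Th.~6.3]{Jou}, the schemes $Y$ and $Y_c=V_c\cap\Pi$ are smooth and irreducible, of dimensions $p+1$ and $p$. Thus $Y$ is a variety, and $f:Y\to C$ is smooth with connected fibres near $c$. It is therefore a fibration.

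We may also assume that $e_1\wedge\dots\wedge e_p$ does not vanish identically on $Y_c$. To see this, consider the pairs $(z,\Pi)$ such that $\Pi$ meets $V_c$ transversally at $z$ and the form is non-zero on the tangent space of $V_c\cap\Pi$ at $z$. They make up a non-empty open subset of the incidence variety. This subset is smooth over the Grassmannian, so its image is open and contains the general $\Pi$.

Lift the equations of $\Pi$ to $W$ and let $\CY$ be the resulting closed subscheme of $\overline\CV$. By properness it lies in $\CV$. By the Jacobian criterion it is smooth over $W$ along $Y$, and hence everywhere. So $f$ is liftable.

By Step 2, the restriction of $e_1\wedge\dots\wedge e_p$ to the generic fibre of $f$ is a section of $\CK(f)$ over $C'$. It depends multilinearly on the forms $e_{\tau(s)}$. As $C'$ varies we obtain a morphism
$$
\omega_{\tau(1)}\otimes\dots\otimes\omega_{\tau(p)}\to\CK(f).
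$$
It is non-zero by the choice of $\Pi$, and its source has positive degree by Lemma \ref{shim}.
\end{proof}

For part (b) we use the cyclic power construction that underlies the Steenrod operations.

\begin{proof}[Proof of Theorem \ref{key}(b)]
Let $\Gamma:=\mZ/p$, with generator $\sigma$, act on $\CA^p$ by cyclic permutation of the factors. Lift an ordinary elliptic curve to $W$ and let $\mathcal{E}$ be a connected \'etale $\Gamma$-cover of the lifting. Its special fibre $E$ is connected. The diagonal action of $\Gamma$ on $\CA^p\times_W\mathcal{E}$ is free, so
$$
\CY:=(\CA^p\times_W\mathcal{E})/\Gamma
$$
is smooth and projective over $\CC$, with geometrically connected fibres. Its special fibre $f:Y\to C$ is a liftable fibration of dimension $4p+2$. By Lemma \ref{shim}, it suffices to embed $\Fr^*U$ in $R^{p+1}f_*\CO_Y$.

For a projective $C$-scheme $\rho:S\to C$ with an action of $\Gamma$ over $C$, put $R^b(S):=R^b\rho_*\CO_S$. Let $\CR^n(S)$ be the equivariant higher direct images of $\CO_S$. There is a spectral sequence
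$$
E_2^{a,b}(S)=H^a(\Gamma,R^b(S))\Longrightarrow\CR^{a+b}(S),
$$
functorial in $S$ (see \cite[Ch.~V]{Gro}). Since the action on $A^p\times E$ is free, we have $\CR^n(A^p\times E)=R^nf_*\CO_Y$.

Consider first $S=A^p$. The zero section is fixed by $\Gamma$, so it splits off the row $b=0$ from the spectral sequence and from its abutment. If $0<b<p$, then $\Gamma$ permutes the K\"unneth components of $R^b(A^p)$ freely, so $E_2^{a,b}=0$ for $a>0$. In the complementary summand of the spectral sequence we thus have $E_2^{a,b}=0$ whenever $a>0$ and $b<p$. The term $E_2^{1,p}$ therefore supports no differential, and it is the smallest step of the filtration of that summand in degree $p+1$. This gives a map
$$
E_2^{1,p}(A^p)\to{\rm Fil}^1\CR^{p+1}(A^p),
$$
which is a section of the natural map in the opposite direction.

Now pull back along $A^p\times E\to A^p$ and consider the composition
$$
E_2^{1,p}(A^p)\to{\rm Fil}^1\CR^{p+1}(A^p\times E)\to E_\infty^{1,p}(A^p\times E)\subseteq E_2^{1,p}(A^p\times E).
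$$
The last inclusion holds because no differential ends in the column $a=1$. The composition is induced by $R^p(A^p)\to R^p(A^p\times E)$, which has an equivariant retraction by the K\"unneth formula. So it is injective, and $E_2^{1,p}(A^p)$ embeds in $R^{p+1}f_*\CO_Y$.

Finally, the K\"unneth component $U^{\otimes p}$ is an equivariant direct summand of $R^p(A^p)$. The element $\sigma$ acts on it by cyclic permutation, since the sign $(-1)^{p-1}$ equals $1$ in $k$. In characteristic $p$ the norm $1+\sigma+\dots+\sigma^{p-1}$ equals $(\sigma-1)^{p-1}$. Hence
$$
H^1(\Gamma,U^{\otimes p})=\ker\bigl((\sigma-1)^{p-1}\bigr)\big/\,{\rm im}(\sigma-1).
$$
The map $u\mapsto u^{\otimes p}$ from $U$ to this sheaf is additive, because $(u+u')^{\otimes p}-u^{\otimes p}-u'^{\otimes p}$ is a norm. It thus defines an $\CO_C$-linear map $\Fr^*U\to H^1(\Gamma,U^{\otimes p})$.

This map is an isomorphism. Indeed, if $(u_l)$ is a local basis of $U$, then $\Gamma$ fixes the tensors $u_l^{\otimes p}$ and permutes the other basis tensors freely. So $\Fr^*U$ is a direct summand of $E_2^{1,p}(A^p)$, and the proof is complete.
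\end{proof}

We close with two remarks.

\begin{remark}
The bound $p+1$ in Theorem \ref{main}(a) comes from the factor $p$ in \eqref{leibniz}. A product of $r$ forms gives the factor $r$ instead, and so the construction needs fibres of dimension at least $p$. Proposition \ref{sharp} shows that this limitation is not particular to the construction.
\end{remark}

\begin{remark}
If the truncation of the de Rham complex of $X$ in degrees $\leqslant r$ is decomposable, then \eqref{ineq} holds in degree $r$. One sees this by twisting the complex by a line bundle and comparing its two hypercohomology spectral sequences. Corollary \ref{maincor} therefore gives another proof of Petrov's theorem \cite[Th.~1.1]{Pet} that the de Rham complex of a liftable variety of dimension $p+1$ can be non-decomposable. It does not recover his stronger statement about the untwisted Hodge spectral sequence. The idea that the obstruction in degree $p$ is governed by $p$-th tensor powers and Frobenius twists, and by the Kodaira--Spencer class for a fibration over a curve, is already present in \cite{Pet}. Our proofs do not use the results of that paper.
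\label{rempet}
\end{remark}

\end{document}
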